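\documentclass[10pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\cR}{\mathcal R}\newcommand{\cH}{\mathcal H}
\newcommand{\ssc}{\mathrm{sc}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\pr}{\operatorname{pr}}
\numberwithin{equation}{section}
\begin{document}

\title{Montonen--Olive duality for rational cameral curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Yau--Zaslow count on an elliptic K3 surface from $\mathfrak{sl}_n$ to every simple Lie algebra, by counting rational cameral curves. We prove that the resulting partition functions satisfy Montonen--Olive duality: they transform with weight twelve times the rank, and the modular inversion exchanges a group with its Langlands dual. The proof is the same in all types, including the exceptional ones. We compute the constant term. For $\mathfrak{sl}_n$ we recover the Hecke transforms which describe the Euler characteristics of moduli spaces of stable sheaves.
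\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main result}
Let $\pi:X\to B=\mathbb P^1$ be a complex elliptic K3 surface with a section $o$ and $24$ nodal fibres. Let $f$ be the class of a fibre. The orthogonal complement $K\subset H^2(X,\Z)$ of $o$ and $f$ is an even unimodular lattice of rank $20$.

For a primitive Mukai vector $v$ and a general polarization, Yoshioka [Y] proved that the moduli space of stable sheaves has the Euler characteristic of the Hilbert scheme $X^{[v^2/2+1]}$. This confirmed the primitive terms of the rank $n$ partition functions
\begin{equation}\label{eq:hecke}
Z_n^{\alpha}(\tau)=\sum_{v=(n,\alpha,m)}\ \sum_{a\mid v}\frac1{a^2}\,
\chi\bigl(X^{[v^2/2a^2+1]}\bigr)\,q^{v^2/2n},
\qquad \alpha\in H^2(X,\Z),\quad q=e^{2\pi i\tau},
\end{equation}
predicted in [VW], [MNVW]. The other terms were interpreted in [TT], [MT]; see also [JK]. In all these works Montonen--Olive duality is read off from the closed formula \eqref{eq:hecke}. The duality is expected for every simple group, but for exceptional groups I know only of conjectural formulas on K3 surfaces, such as those of [JS].

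We approach the problem as Yau and Zaslow did. A $G$-bundle on $X$ which is semistable on the general fibre has a cameral curve. This is a Weyl group cover of $B$ inside the tensor product of the elliptic fibration with the cocharacter lattice. The bundles with a given general cameral curve are described by a Prym variety [Do], [FMW]. The argument of [YZ], [Be] suggests that only those curves should be counted whose normalization has a Prym variety of dimension $0$. We call them \emph{rational}. For $SL_n$ they correspond to rational curves in $X$ of degree $n$ over $B$.

Let $\g$ be a simple Lie algebra of rank $r$, with Weyl group $W$ and Langlands dual $\check\g$. Let $\Pi$ be the quotient of the coweight lattice by the coroot lattice. Let $\nu\in\{1,2,3\}$ be the ratio of the squared root lengths, and let $r_s$ be the number of short simple roots ($r_s=0$ if $\nu=1$).

A simply branched $W$-cover with zero-dimensional Prym variety and no invariant vector has $2r$ branch points. To such a cover we attach a lattice of rank $24r$, carrying a Hodge structure with $h^{2,0}=2r$. The ways of mapping the cover to a cameral curve correspond to the Hodge classes $\gamma$ of this lattice, so the problem has expected dimension $0$. A class $\gamma$ has a charge $k=-\gamma^2/2$ and a 't Hooft flux $w\in\Pi\otimes K$. Intersection theory on the space of admissible covers gives virtual numbers $N_{w,k}\in\Q$ (Definition \ref{def:N}). We set
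\[
Z_{\g,w}(\tau)=\sum_k N_{w,k}\,q^k .
\]

\begin{thm}\label{thm:main}
Let $\g$ be any simple Lie algebra and let $w\in\Pi\otimes K$.
\begin{enumerate}
\item The series $Z_{\g,w}$ converges on the upper half plane and is invariant under deformations of the fibration $X$. Its exponents are non-negative and congruent to each other modulo $\Z$. They are integers if $w=0$.
\item With the natural $\Q/\Z$-valued pairing of $\Pi\otimes K$ and $\check\Pi\otimes K$,
\begin{equation}\label{eq:S}
Z_{\g,w}\Bigl(-\frac1{\nu\tau}\Bigr)=
\frac{\nu^{12(r-r_s)}\,\tau^{12r}}{|\Pi|^{10}}
\sum_{\check w\in\check\Pi\otimes K}e^{2\pi i(w,\check w)}\,Z_{\check\g,\check w}(\tau).
\end{equation}
\item Call $g\in W$ elliptic if it has no eigenvalue $1$ in the reflection representation. Write its eigenvalues as $e^{2\pi i\theta_1},\dots,e^{2\pi i\theta_r}$ with $0<\theta_i<1$. Then
\[
N_{0,0}=\frac1{|W|}\sum_{g\ \mathrm{elliptic}}c_g^2>0,\qquad
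c_g=\frac{\theta_1\cdots\theta_r}{r!}\sum_{g=s_1\cdots s_r}\nu^{(b(s)-r_s)/2}.
\]
The last sum is over the factorizations of $g$ into $r$ reflections, and $b(s)$ is the number of factors belonging to short roots.
\end{enumerate}
\end{thm}

For a connected group $G$ with Lie algebra $\g$, put $Z_G=\sum_{w\in\pi_1(G)\otimes K}Z_{\g,w}$. Summing \eqref{eq:S} over $w$ gives the duality in its usual form.

\begin{cor}
If $\check G$ is the Langlands dual of $G$, then
\[
Z_G\Bigl(-\frac1{\nu\tau}\Bigr)=\nu^{12(r-r_s)}
\Bigl(\frac{|\pi_1(G)|}{|\pi_1(\check G)|}\Bigr)^{10}\tau^{12r}\,Z_{\check G}(\tau).
\]
In particular $Z_{E_8}$ is a non-cuspidal modular form of weight $96$ for $SL_2(\Z)$. The series $Z_{G_2}$ and $Z_{F_4}$ are non-zero modular forms of weights $24$ and $48$ for the Hecke groups generated by $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\nu\tau$.
\end{cor}

These Hecke groups are the duality groups predicted in [AKS]. In type A our series is \eqref{eq:hecke}, averaged over the flux along $f$ and with the contribution of point-like instantons removed.

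\begin{thm}\label{thm:A}
Let $\g=\mathfrak{sl}_n$, and let $w\in K/nK$ be the class of $\xi\in K$. Then
\[
\frac{Z_{\g,w}(\tau)}{\eta(\tau)^{24n}}=\frac1n\sum_{d=0}^{n-1}Z_n^{\xi+df}(\tau).
\]
\end{thm}

Outside type A, I do not prove that the $N_{w,k}$ are Euler characteristics of moduli spaces of $G$-bundles. Theorem \ref{thm:main} therefore settles the curve-counting form of the duality, and not its formulation by Euler characteristics. Non-reduced cameral curves are counted here as in Gromov--Witten theory, and other regularizations may differ from this one. For $G_2$, for instance, part (3) gives $N_{0,0}=905/5184$, while the Yang--Mills matrix integral attached to the trivial bundle has the value $151/864=906/5184$ [St].

\subsection{Outline of the proof}
Exchanging $\g$ and $\check\g$ does not change the space of covers or the real Hodge structures on it. By Poincar\'e duality it replaces the lattice by its dual (Lemma \ref{lem:lattice}). Hence \eqref{eq:S} follows from Poisson summation, provided that $Z_{\g,w}$ is the integral of a theta series.

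Over a compact base this would be the theorem of Kudla and Millson [KM]. Their theorem was applied to curve counting in [MP], [KMPS], and to sections of base-changed elliptic fibrations by Greer [Gr] and in [GHS]. These are the closest earlier works. Our Hodge structures degenerate, however, along a normal crossing divisor on which the monodromy of the cover acquires an invariant vector $v$. Degenerations usually destroy holomorphic modularity [EGT], [Ga2].

Here we use that $X$ is a K3 surface. If $\sigma$ is its $2$-form, then $v\otimes\sigma$ gives two positive directions which are almost flat near the boundary. In section 2 we show that they annihilate every boundary term. We write the Kudla--Millson form as a Mathai--Quillen form, following [Ga1], [Br] (see also [GGI]). Partial Poisson summation at the boundary is the method of Funke and Millson [FM].

Section 1 contains the definitions and the geometry of the boundary. We prove Theorem \ref{thm:main}\,(3) in section 3 and Theorem \ref{thm:A} in section 4.

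\section{Preliminaries}

\subsection{Notation}
Let $\Delta\subset B$ be the set of the $24$ critical values. We put $\cR=R^1\pi_*\Z$ on $B\setminus\Delta$ and $\cH=\pi_*\omega_{X/B}\cong\mathcal O(2)$. We write $j$ for the inclusion of any open subset of $B$, so that $K=H^1(B,j_*\cR)$. Since $X$ is simply connected, the vanishing cycles generate $\cR$.

We normalize $\sigma$ by $(\re\sigma)^2=1$. We regard it as a closed $1$-form with values in $\cR_\C$, which generates $\omega_B\otimes\cH$. Let $z$ be a coordinate centred at a point of $\Delta$. A generator of $\cH$ has squared Hodge norm comparable to $|\log|z||$. A flat section of $\cR$ on a sector has squared norm $O(|\log|z||)$, and the invariant section is bounded.

Let $V$ be the real span of the coroots, with the invariant inner product for which short coroots have square $2$. We identify $V$ with $V^*$. Let $\Lambda_\ssc\subset\Lambda_\ad$ be the coroot and coweight lattices, and $\check\Lambda_\ssc\subset\check\Lambda_\ad$ the root and weight lattices. The corresponding inner product for $\check\g$ is $\nu$ times ours.

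A point of the fibre of $\overline M_{0,24+2r}\to\overline M_{0,24}$ over $(B,\Delta)$ is a tree $C$ of rational curves with a contraction $p:C\to B$. We call the component mapping onto $B$ the main component, and the others bubbles. Let $Y$ be the stack of admissible $W$-covers $\tilde C\to C$, in the sense of [ACV], which
\begin{itemize}
\item are unramified at the first $24$ marked points,
\item have a reflection as monodromy at each of the other $2r$ points, and
\item satisfy $H^0(\tilde C,V)^W=0$.
\end{itemize}
It is a smooth proper Deligne--Mumford stack of dimension $2r$. The locus $Y^\circ$ where $C=B$ is the complement of a normal crossing divisor $\bigcup D_i$ with smooth components. Near a node belonging to $D_i$, the universal cover $\tilde C$ is given by $uu'=t_i$, where $t_i$ is an equation of $D_i$. We let $u$ be the coordinate on the side of the main component.

The cover makes $V$ and its lattices into local systems. We abbreviate $H^*(\tilde C,V\otimes-)^W$ to $H^*(C,V\otimes-)$. The Chevalley--Weil formula gives $\chi(C,V\otimes\mathcal O)=r-2r/2=0$. Hence at every point of $Y$
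\begin{equation}\label{eq:genus0}
H^0(C,V\otimes\mathcal O)=H^1(C,V\otimes\mathcal O)=0 .
\end{equation}
It follows that
\[
F=H^1(C,V\otimes p^*\cH^{-1}),\qquad
F^\vee=H^0(\tilde C,V\otimes\omega_{\tilde C}\otimes p^*\cH)^W
\]
are dual vector bundles of rank $2r$ on $Y$.

Over $Y^\circ$ we put $L_\R=H^1(B,j_*(V\otimes\cR))$. By [Z], this is a polarized variation of Hodge structure of weight $2$ with $H^{2,0}=F^\vee$. Its rank is $24r+2\cdot2r-4r=24r$. We decompose $L_\R=L^+\oplus L^-$, where $L^-$ is the real $(1,1)$-part. The intersection form is positive on $L^+$, of rank $4r$, and negative on $L^-$. Thus
\[
\gamma^2=|\gamma^+|^2-|\gamma^-|^2,\qquad \|\gamma\|^2=|\gamma^+|^2+|\gamma^-|^2 .
\]
The Hodge norm $\|\gamma\|$ is the $L^2$-norm of the harmonic $1$-form in the class $\gamma$, which is the shortest representative [Z]. Pairing with $H^{2,0}$ identifies $L^+$ with $F$ as a real bundle, and orients it.

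\subsection{Some results from Hodge theory}
Consider a polarized integral variation of weight $2$ on the complement of $t_1\cdots t_a=0$ in a polydisc, with unipotent monodromy. The following hold after shrinking the polydisc.

\smallskip\noindent
(H1) ([Sch], [CKS]) The sections of $H^{2,0}$ whose norm is bounded by a power of $\sum|\log|t_i||$ form a vector bundle on the polydisc, the canonical extension. The pairing of such a section with a flat section is a polynomial in the $\log t_i$ with holomorphic coefficients. If all these sections are bounded near a general point of $t_i=0$, then the monodromy around this divisor is trivial and the variation extends across it.

\smallskip\noindent
(H2) ([Sch], [CKS]) In a flat basis on a sector, the Hodge metric and its inverse are bounded by a power of $\sum|\log|t_i||$. The second fundamental form of $L^+$ is bounded in the logarithmic frame, which consists of the $dt_i/t_i$ and the differentials of the other coordinates.

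\smallskip\noindent
(H3) ([Sn]) The covering space of integral classes $\gamma$ of given square is dense in a normal analytic space on which $\gamma\mapsto\gamma^+$ extends to a finite map to the dual of the canonical extension. (In weight $2$, the sheaf $F_{-1}\mathcal M$ of [Sn] is the canonical extension of $H^{2,0}$.)

\subsection{The lattices}
Fix a point of $Y^\circ$, and let $U\subset B$ be the complement of $\Delta$ and of the branch points. Some disc contains $\Delta$ and no branch point. Since the vanishing cycles generate $\cR$, we get
\[
H^0(U,M\otimes\cR)=H^2_c(U,M\otimes\cR)=0
\]
for every $W$-module $M$. So for $\Lambda=\Lambda_\ssc$ or $\Lambda_\ad$, the group $H^1(U,\Lambda\otimes\cR)$ is torsion free and surjects onto the cohomology of the loops around the punctures. We define $L=L_\ssc$ or $L_\ad$ by the exact sequence
\begin{equation}\label{eq:L}
0\to L\to H^1(U,\Lambda\otimes\cR)\to
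\Lambda^{\oplus24}\oplus\bigoplus_{x}(\Lambda/\Z\alpha_x^\vee)\otimes\cR_x\to0 .
\end{equation}
Here $x$ runs over the branch points, and $\alpha_x^\vee$ is the coroot of the reflection at $x$. Equivalently, $L_\ssc$ consists of the classes which are torsion on all the loops, and $L_\ad$ of those which vanish on them. Both are lattices in $L_\R$. The root and weight lattices, with $\alpha_x$ in place of $\alpha_x^\vee$, give $\check L_\ssc$ and $\check L_\ad$. Let $b$ be the number of branch points for which $\alpha_x$ is short.

\begin{lem}\label{lem:lattice}
\begin{enumerate}
\item $L_\ad/L_\ssc=\Pi\otimes K$ canonically.
\item The dual of $L_\ssc$ is $\check L_\ad$. Modulo $\Z$, the pairing of $L_\ad$ with $\check L_\ad$ is the natural pairing of $\Pi\otimes K$ with $\check\Pi\otimes K$.
\item $[\check L_\ad:L_\ssc]=|\Pi|^{20}\,\nu^{20r_s+2b}$.
\item $L_\ssc$ is even, and $(L_\ssc,L_\ad)\subset\Z$.
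\end{enumerate}
\end{lem}

\begin{proof}
(1) The group $W$ acts trivially on $\Pi$. The snake lemma, applied to \eqref{eq:L}, identifies the quotient with $H^1(B,j_*(\Pi\otimes\cR))=\Pi\otimes K$.

(2) The lattice $L_\ssc$ is saturated in $H^1(U,\Lambda_\ssc\otimes\cR)$. By Poincar\'e duality, its dual is the image of $H^1_c(U,\check\Lambda_\ad\otimes\cR)$, which is $\check L_\ad$. The second assertion is the naturality of the cup product.

(3) Put $d=[\check\Lambda_\ad:\Lambda_\ssc]=|\Pi|\nu^{r_s}$, and compare the sequences \eqref{eq:L} for $L_\ssc$ and $\check L_\ad$. The middle terms have index $d^{-2\chi(U)}=d^{44+4r}$. For the right-hand terms, the order of the cokernel divided by that of the kernel is
\[
d^{24}\prod_x\bigl(d/[\Z\alpha_x:\Z\alpha_x^\vee]\bigr)^2=d^{24+4r}\nu^{-2b}.
\]
The quotient of these numbers is $d^{20}\nu^{2b}$.

(4) The second assertion follows from $L_\ad\subset\check L_\ad$. For the first, consider the Heisenberg group $(V\otimes\cR)\times\R$, with product
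\[
(m,t)(m',t')=(m+m',\,t+t'+\langle m,m'\rangle/2).
\]
Let $e_1,e_2$ be a symplectic basis of $\cR$. The pairs $(x\otimes e_1+y\otimes e_2,t)$ with $x,y\in\Lambda_\ssc$ and $t\in(x,y)/2+\Z$ form a subgroup $H_\Z$. It is stable under $W\times SL_2(\Z)$, because $\Lambda_\ssc$ is even.

A cocycle for $\gamma\in L_\ssc$ sends each standard generator of $\pi_1(U)$ to an affine map with a linear part $g$ and a fixed point $m$. Lift this map to $(m,0)g(m,0)^{-1}$. The product of the lifts is central, and by the cocycle formula for the cup product it equals $\pm\gamma^2/2$. At a point of $\Delta$ we may take $m$ integral. At a branch point the lift is $(\alpha_x^\vee\otimes e,0)g$ with $e\in\cR$. So all the lifts lie in $H_\Z\rtimes(W\times SL_2(\Z))$, and $\gamma^2/2\in\Z$.
\end{proof}

We write $L_w\subset L_\ad$ for the coset of $L_\ssc$ given by $w\in\Pi\otimes K$.

\subsection{The boundary and the invariants}
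For $y\in Y$, let $\Sigma_y\subset B$ be the image of the $2r$ branch points, and put $V_y=H^0(B\setminus\Sigma_y,V)$. For $v\in V_y$, let $\psi_v\in F_y^\vee$ be the form which equals $v\otimes\sigma$ on the main component and $0$ on the bubbles.

Locally on $Y$, let $V_i$ be the space $V_y$ at a general point of $D_i$. Then $V_i\subset V_y$ for all $y\in D_i$, and for $v\in V_i$ the $\psi_v$ form a holomorphic section of $F^\vee|_{D_i}$. We call $D_i$ \emph{essential} if $V_i\neq0$. We call it \emph{nodal} if one of the first $24$ marked points lies on the bubble side of its node. Let $Y^\flat$ be the complement of the essential divisors.

\begin{lem}\label{lem:ext}
The local monodromy of $L_\R$ is unipotent, $F^\vee$ is the canonical extension of $H^{2,0}$, and the variation extends to $Y^\flat$. The Hodge metric on $F^\vee$ is bounded below by a smooth metric on $Y$.
\end{lem}

\begin{proof}
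The monodromy around $D_i$ acts on $\tilde C$ by Dehn twists along disjoint circles. It is trivial on the main side. On the bubble side it acts only on $\cR$, through a power of a Picard--Lefschetz transformation. By the Mayer--Vietoris sequence it is unipotent.

On a neck, a section of $F^\vee$ is $g(u,u')\,du/u$ times a generator of $\cH$, with $g$ holomorphic. Each neck has length $O(|\log|t_i||)$, and on it the generator has squared norm $O(\sum|\log|t_i||)$. On the rest of the curve the same bound holds up to integrable logarithmic singularities. So sections of $F^\vee$ have logarithmic growth. A non-zero element of $F_y^\vee$ is non-zero on some component, which gives the lower bound. By the lower bound, a section of logarithmic growth has holomorphic coefficients in a frame of $F^\vee$. Hence $F^\vee$ is the canonical extension.

Suppose that $V_i=0$, and take a general point of $D_i$. There is one bubble $C_1$. By \eqref{eq:genus0} and the normalization sequence, $H^1(C_1,V\otimes\mathcal O)=0$, and every vector invariant at the node is invariant on $C_1$. By the residue theorem on $C_1$, an element of $F^\vee$ has no residue at the node. By Serre duality it then vanishes on $C_1$. So nearby it is $O(t_i)$ on the bubble, and $g$ is divisible by $u$. Its norm is therefore bounded, and (H1) applies.
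\end{proof}

By (H3), the graphs of $\gamma^+$ for $\gamma\in L_w$ with $\gamma^2=-2k$ close up to a locally finite analytic cycle $\Gamma_{w,k}$ of dimension $2r$ in the total space of $F$.

\begin{defn}\label{def:N}
We set
\[
N_{w,k}=\frac1{(2r)!}\sum_{Y'}\nu^{b/2-r_s}\;\Gamma_{w,k}\cdot Y' ,
\]
where $Y'$ runs over the connected components of the zero section $Y\subset F$, and the dot is the intersection number.
\end{defn}

Thus $N_{w,k}$ is the virtual number of covers with a Hodge class of flux $w$ and charge $k$. The factor $(2r)!$ forgets the order of the branch points, and the weight is $1$ if $\g$ is simply laced. If $k<0$, then $|\gamma^+|^2\geq-2k$. By the last assertion of Lemma \ref{lem:ext}, $\Gamma_{w,k}$ then misses the zero section, so $N_{w,k}=0$.

\subsection{Almost flat periods}
We shall use the following operation. Let $z$ be a coordinate centred at a point of $B$. The primitive $h=\int_0^z\sigma$ is a single-valued section of $\cR_\C$ on the punctured disc, of norm $O(|z\log|z||)$. Let $\chi$ vanish for $|z|\le\rho$ and equal $1$ for $|z|\geq2\rho$, with $d\chi=O(1/\rho)$. To \emph{cut off $\sigma$ at radius $\rho$} is to replace it by $d(\chi h)$ on the disc. This preserves its class and changes it by $O(\rho|\log\rho|)$ in $L^2$.

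For each essential $D_i$ choose a metric on $\mathcal O(D_i)$ with $|t_i|\le1$, and put $l_i=-\log|t_i|$. Let $\varrho$ be the maximum of the $l_i$ for nodal essential $D_i$ and of the $l_i^{1/2}$ for the other essential $D_i$. For large $R$, the set $Y_R=\{\varrho\le R\}$ is a compact orbifold with corners in $Y^\flat$.

We work in finitely many charts and sectors. Forms are measured in the logarithmic frame of the essential divisors. The letters $c$ and $A$ denote positive constants independent of $R$.

\begin{lem}\label{lem:flat}
Near each point with $\varrho=R\gg0$ there are an essential $D_i$ with $l_i\geq R$, a flat rational isotropic subspace $I\subset L_\R$, and a holomorphic section $\psi$ of $F^\vee$, with the following properties at that point.
\begin{enumerate}
\item $I\cap L_\ssc$ has a basis of vectors of norm $O(R^{-1/2})$.
\item $\psi|_{D_i}=\psi_v$ for a unit vector $v\in V_i$. In particular $\|\psi\|\geq c$.
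\item For every real flat section $\gamma\perp I$, we have $d(\gamma,\psi)=O(e^{-cR}\|\gamma\|)$. If $\gamma\in I$, then also $(\gamma,\psi)=O(e^{-cR}\|\gamma\|)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $D_i$ which realizes the maximum $\varrho$. Its neck is an annulus in $B$ of modulus at least $cl_i$, and $V_i$ is a constant subsystem of $V$ on the neck and on its main side. Let $I$ be spanned by the classes of the forms $v\otimes e\,d\phi$. Here $v\in V_i$, $e$ is a flat section of $\cR_\R$ on the neck, and $\phi$ increases from $0$ to $1$ across it. Clearly $I$ is rational and isotropic.

Taking $\phi$ linear in $\log|u|$ shows that such a class has squared norm $O(\sup\|e\|^2/l_i)$. If $D_i$ is nodal, then $e$ is bounded and $l_i=R$. Otherwise $l_i=R^2$ and $\|e\|^2=O(1+\sum l_{i'})$, where $i'$ runs over the nodal necks which separate our neck from the main component. These are essential, since $V_{i'}\supset V_i$. Hence $l_{i'}\le R$, and (1) follows.

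Let $\psi$ be any holomorphic extension of $\psi_v$ to the chart. This gives (2).

If $\gamma\perp I$, then the $V_i$-component of $\gamma$ on the main side vanishes on the neck. It therefore extends to a unique class $t(\gamma)\in V_i\otimes K$. This class is locally constant, and it is $0$ for $\gamma\in I$. Now let $t_i\to0$ along a ray at a general point of $D_i$. Then $\psi-v\otimes\sigma=O(t_i)$ on the main part and on the neck, and $\psi=O(t_i)$ on the bubble. Cut off $v\otimes\sigma$ at the inner end of the neck and extend it by zero. The resulting closed form has pairing $(t(\gamma),v\otimes\sigma)$ with $\gamma$, and it differs from $\psi$ by $O(|t_i|^{1/2})$ in $L^2$. Since $\|\gamma\|$ has logarithmic growth,
\[
(\gamma,\psi)-(t(\gamma),v\otimes\sigma)\longrightarrow0 .
\]
By (H1), this difference is a polynomial in logarithms with holomorphic coefficients on the whole chart. So all its coefficients are divisible by $t_i$. Together with (H2) this proves (3).
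\end{proof}

\subsection{Moving the zero section}
By a multisection of $F$ we mean an unordered family of a fixed number of sections, which are locally smooth. We call them its branches.

\begin{lem}\label{lem:s}
There is a multisection of $F$ on $Y$ whose branches $s$ have the following properties.
\begin{enumerate}
\item For $v\in V_i$, the function $(s,\psi_v)$ is locally constant on $D_i$.
\item For each $k$ there is a $c>0$ such that $|\gamma^+-s|\geq c$ wherever $\varrho$ is large, for all $\gamma\in L_\ad$ with $\gamma^2=-2k$.
\end{enumerate}
\end{lem}

\begin{proof}
Contraction with $\re\sigma$ maps $\Lambda_\ssc\otimes K\otimes\Q$ onto a countable subset $S$ of $V$. Choose a $W$-orbit $O\subset V$ such that no projection of an element of $O$ to a non-zero subspace $V^{W'}$, $W'\subset W$, lies in $S$. It defines a finite subset of each fibre of the local system $V$.

Cover $Y$ by finitely many open sets $U_a$, with a partition of unity $\chi_a$. We choose them together with disjoint unions $\Delta_a$ of small discs in $B$, such that for $y\in U_a$ the set $\Sigma_y$ lies in $\Delta_a$ and meets each disc. Put $V_a=H^0(B\setminus\Delta_a,V)$. For $v\in V_a$ define a section $\iota_a(v)$ of $F$ on $U_a$ by
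\[
(\iota_a(v),\eta)=c_a\int_{B\setminus\Delta_a}(v\otimes\re\sigma)\wedge\eta
\quad(\eta\in F^\vee),\qquad
c_a^{-1}=\int_{B\setminus\Delta_a}\re\sigma\wedge\sigma .
\]
Given $y$, the complement of all the $\overline\Delta_a$ with $y\in U_a$ has one component of more than half the area of $B$. Choose a point $x$ in this component. For $u\in O$ in the fibre at $x$, put
\[
s_u=\sum_a\chi_a\,\iota_a(\pr_{V_a}u).
\]
Parallel transport inside the component permutes $O$ and commutes with every $\pr_{V_a}$. So the family $(s_u)$ does not depend on $x$, and it is a multisection. Since $V_y\subset V_a$, we have $(s_u,\psi_v)=(u,v)$ for $v\in V_y$. This proves (1).

Suppose that (2) fails. Then there are points $y_n\in Y^\circ$ converging to some $y$ with $V_y\ne0$, and classes $\gamma_n$ with $|\gamma_n^+-s_u|\to0$. The Hodge norm of $s_u$ is bounded by Lemma \ref{lem:ext}, so $\|\gamma_n\|$ is bounded.

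Around each point of $\Sigma_y$ there are annuli which enclose the nearby branch points and whose moduli tend to infinity. For $v\in V_y$, the classes $v\otimes e\,d\phi$ on these annuli have norm tending to $0$. By integrality they are orthogonal to $\gamma_n$ for large $n$. Hence the $V_y$-component of $\gamma_n$ extends to a class $t_n\in\pr_{V_y}(\Lambda_\ad)\otimes K$. Pairing $\gamma_n$ with fixed compactly supported forms which represent a basis of $V_y\otimes K$, we see that the $t_n$ are bounded. So we may assume that $t_n=t$.

Take $v\in V_y$, and cut off $v\otimes\re\sigma$ at radius $\rho$ around $\Sigma_y$. For large $n$ this gives a closed form $\alpha$ with a class $\kappa\in L_\R$. We have $\kappa^2=|v|^2$ and $\|\alpha\|_{L^2}^2=|v|^2+o(1)$ as $\rho\to0$, uniformly in $n$. Representing $\kappa$ by its harmonic form, we obtain
\[
2|\kappa^-|^2+\|\alpha-\kappa\|_{L^2}^2=\|\alpha\|^2_{L^2}-\kappa^2=o(1).
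\]
In particular $(s_u,\kappa^+)=(u,v)+o(1)$. Let $n\to\infty$ and then $\rho\to0$ in the identity $(t,v\otimes\re\sigma)=(\gamma_n,\kappa)$. We get $(t,v\otimes\re\sigma)=(u,v)$. This means that $\pr_{V_y}u\in S$, a contradiction.
\end{proof}

\section{The duality}

\subsection{Theta forms}
Let $\nabla$ be the projection of the flat connection to $L^+$. At a given point choose an orthonormal basis $n_\alpha$ of $L^-$. Extend it to flat sections and put $\beta_\alpha=\nabla(n_\alpha^+)$. If $\gamma$ is flat and $\gamma^-=\sum c_\alpha n_\alpha$ at the point, then at that point
\begin{equation}\label{eq:nabla}
\nabla\gamma^+=\sum c_\alpha\beta_\alpha .
\end{equation}
The Gauss equation reads $\nabla^2x=\sum(x,\beta_\alpha)\wedge\beta_\alpha$.

We compute in the graded tensor product of the differential forms with $\bigwedge L^+$. We write $\iota$ for contraction and $\int^{\mathrm{Ber}}$ for the coefficient of the oriented volume element of $L^+$. The pull-back of the Mathai--Quillen Thom form [MQ] by a section $x$ of $L^+$ is
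\begin{equation}\label{eq:MQ}
\varphi(x)=\pm(2\pi)^{-2r}\int^{\mathrm{Ber}}
\exp\Bigl(-\frac{|x|^2}2-\nabla x-\frac12\sum_\alpha\beta_\alpha^2\Bigr).
\end{equation}
The sign is chosen so that the fibre integral is $1$. The form is closed, because $\nabla+\iota_x$ annihilates the exponent. Put
\[
\Theta_w(\tau)=\sum_{\gamma\in L_w}\varphi(\lambda_0\gamma^+)\,q^{-\gamma^2/2},
\qquad\lambda_0=\sqrt{4\pi\im\tau}.
\]
This is the Kudla--Millson theta form, of top degree on $Y^\flat$. By \eqref{eq:nabla}, its general term is
\[
(\im\tau)^{2r}\,\bigl(e^{-\triangle/8\pi\im\tau}P\bigr)(\gamma^-)\,
e^{\pi i\tau|\gamma^-|^2-\pi i\bar\tau|\gamma^+|^2},
\]
where $P$ is a form-valued homogeneous polynomial of degree $4r$ on $L^-$ and $\triangle$ is the Laplacian. Poisson summation for such a series ([Bo, \S4]) produces the factor
\[
|\tau|^{-4r}\,\tau^{4r}(\tau/i)^{10r}(i\bar\tau)^{2r}=\tau^{12r}.
\]
Multiplying the inner product by $\nu$ has the same effect as multiplying $\tau$ by $\nu$. So if $\check\Theta$ denotes the theta form of $\check\g$, Lemma \ref{lem:lattice} gives
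\begin{equation}\label{eq:poisson}
\Theta_w\Bigl(-\frac1{\nu\tau}\Bigr)=
\frac{(\nu\tau)^{12r}}{|\Pi|^{10}\,\nu^{10r_s+b}}
\sum_{\check w}e^{2\pi i(w,\check w)}\,\check\Theta_{\check w}(\tau).
\end{equation}

\subsection{Estimate}
Fix a point with $\varrho=R$, and take $I$ and $\psi$ as in Lemma \ref{lem:flat}. Let $s$ be a branch from Lemma \ref{lem:s}. Let $\lambda$ and $T$ be functions of one extra real variable $\theta$, with bounded derivatives, such that $\lambda_0\le\lambda\le R^{1/4}$ and $0\le T\le1$.

For $\gamma\perp I$, let $\gamma'$ be the shortest vector of $\gamma+I$. Then $\gamma'^\pm\perp I^\pm$ and $\gamma'^2=\gamma^2$.

\begin{lem}\label{lem:key}
Let $\gamma\perp I$, and let $\delta$ be the distance from $\gamma^+-Ts$ to $I^+$. Then, as a form in $\theta$ and the coordinates of $Y^\flat$,
\[
\sum_{a\in I\cap L_\ssc}\varphi\bigl(\lambda((\gamma+a)^+-Ts)\bigr)
=O\bigl(e^{-c\sqrt R}\,(1+\|\gamma'\|)^A\,e^{-\lambda^2\delta^2/2}\bigr).
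\]
\end{lem}

\begin{proof}
Since $I$ is isotropic, $|a^+|=|a^-|$ for $a\in I$. Choose $\gamma_0\in\gamma+I$ such that $x=\lambda(\gamma_0^+-Ts)$ is orthogonal to $I^+$ at our point. Then $|x|=\lambda\delta$ and $\|\gamma_0-\gamma'\|=O(1)$. As a function of $a\in I$, the form $\varphi(x+\lambda a^+)$ is a polynomial times $e^{-\lambda^2\delta^2/2}e^{-\lambda^2|a^+|^2/2}$. The coefficients of the polynomial are $O(R^A(1+\|\gamma'\|)^A)$.

We apply Poisson summation on $I$. By (H2), the inverse covolume is $O(R^A)$. By Lemma \ref{lem:flat}\,(1), the non-zero dual vectors have length at least $c\sqrt R$. Since $\lambda^2\le\sqrt R$, their total contribution satisfies the stated bound. It remains to estimate $\int_I\varphi(x+\lambda a^+)\,da$.

Choose a flat basis $a_1,\dots,a_m$ of $I$ such that the $e_i=a_i^+$ are orthonormal at our point. Then the $a_i^-$ are orthonormal too, and we take them as $n_1,\dots,n_m$. For $a=\sum c_ia_i$, \eqref{eq:nabla} gives
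\[
\nabla(\lambda a^+)=\sum_i\lambda c_i\Bigl(\beta_i+\frac{d\lambda}\lambda e_i\Bigr).
\]
The Gaussian integral over the $\lambda c_i$ adds $\frac12\sum_i(\beta_i+\frac{d\lambda}\lambda e_i)^2$ to the exponent of \eqref{eq:MQ}. This cancels the curvature terms with $\alpha\le m$. So the integral is a constant multiple of $\lambda^{-m}\int^{\mathrm{Ber}}e^{E}$, where
\[
E=-\frac{|x|^2}2-\nabla x-\frac12\sum_{\alpha>m}\beta_\alpha^2
+\sum_{i\le m}\frac{d\lambda}\lambda e_i\,\beta_i .
\]

Let $\ell$ be $\re\psi$ or $\im\psi$. We write $\approx$ for equality up to $O(e^{-cR}(1+\|\gamma'\|)^A)$, and apply Lemma \ref{lem:flat}\,(3) to four kinds of flat sections orthogonal to $I$.
\begin{itemize}
\item For $a_i$ it gives $(e_i,\ell)\approx0$.
\item For $n_\alpha$ with $\alpha>m$ it gives $(\beta_\alpha,\ell)=d(n_\alpha,\ell)\approx0$.
\item For the flat section whose value at our point is $x$, it gives $(x,\nabla\ell)\approx0$.
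\item For $\gamma_0$ it gives $d(\gamma_0,\ell)\approx0$.
\end{itemize}
Moreover $d(s,\ell)\approx0$, because $(s,\psi)$ is smooth on $Y$ and constant on $D_i$. Hence
\[
(\nabla x,\ell)=d(x,\ell)-(x,\nabla\ell)\approx0\pmod{d\theta}.
\]
It follows that $\iota_\ell E\approx0$ modulo $d\theta$ for both choices of $\ell$, and that $\iota_{\re\psi}\iota_{\im\psi}E\approx0$. Since $d\theta\wedge d\theta=0$, we obtain
\[
e^{|x|^2/2}\,\iota_{\re\psi}\iota_{\im\psi}e^E\approx0 .
\]
The vectors $\re\psi,\im\psi\in L^+$ are orthogonal and have length at least $c$. Therefore $e^{|x|^2/2}\int^{\mathrm{Ber}}e^E\approx0$, as required.
\end{proof}

Fix $w$ and $k$, and put
\[
\vartheta(\lambda,T)=\underset{s}{\operatorname{average}}
\sum_{\gamma\in L_w,\ \gamma^2=-2k}\varphi\bigl(\lambda(\gamma^+-Ts)\bigr),
\]
the average being over the branches. This is a closed form on $Y^\flat\times\R_{>0}\times[0,1]$.

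\begin{cor}\label{cor:decay}
Where $\varrho=R$, we have $\Theta_w(\tau)=O(e^{-c\sqrt R})$, locally uniformly in $\tau$. The same bound holds for $\vartheta(\lambda,T)$, with $\lambda$ and $T$ as in Lemma \ref{lem:key}.
\end{cor}

\begin{proof}
In $\Theta_w$, each term has Gaussian decay in $\|\gamma\|$. The same is true in $\vartheta$, because $\|\gamma\|^2=2|\gamma^+|^2+2k$ and $s$ is bounded. By (H2), a ball of radius $M\geq1$ contains $O((RM)^A)$ lattice points, both in $L_\R$ and in $I^\perp/I$.

If $\gamma$ is not orthogonal to $I$, then $\|\gamma\|\geq c\sqrt R$ by Lemma \ref{lem:flat}\,(1). These terms contribute $O(e^{-cR})$. We group the other terms into cosets of $I\cap L_\ssc$, on each of which $\gamma^2$ is constant, and apply Lemma \ref{lem:key}. We have $\delta\geq|\gamma'^+|-T|s|$, so the resulting bounds have Gaussian decay in $\|\gamma'\|$. Their sum is $O(e^{-c\sqrt R})$.
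\end{proof}

\subsection{Proof of Theorem \ref{thm:main} (1) and (2)}

\begin{prop}\label{prop:int}
For each component $Y'$ of $Y$,
\[
\int_{Y'\cap Y^\flat}\Theta_w(\tau)=\sum_k(\Gamma_{w,k}\cdot Y')\,q^k ,
\]
and the integral converges absolutely and locally uniformly in $\tau$.
\end{prop}

\begin{proof}
We write $Y$ for $Y'$. The volume of $Y_R$ in the logarithmic frame grows polynomially, so Corollary \ref{cor:decay} gives the convergence. The $k$-th Fourier term of the integral is $q^k\int_{Y^\flat}\vartheta(\lambda_0,0)$.

Consider the path in the $(\lambda,T)$-plane which goes from $(\lambda_0,0)$ to $(\lambda_0,1)$ and then to $(\infty,1)$. We apply Stokes' theorem to the product of $Y_R$ with this path. On $\partial Y_R$, the part with $\lambda\le R^{1/4}$ contributes $O(e^{-c\sqrt R})$ by Corollary \ref{cor:decay}. For $\lambda\geq R^{1/4}$, Lemma \ref{lem:s}\,(2) bounds $\vartheta(\lambda,1)$ on $\partial Y_R$ by $(R\lambda)^Ae^{-c\lambda^2}$. Hence
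\begin{equation}\label{eq:stokes}
\int_{Y_R}\vartheta(\lambda_0,0)=\lim_{\lambda\to\infty}\int_{Y_R}\vartheta(\lambda,1)+O(e^{-c\sqrt R}).
\end{equation}

The number $\Gamma_{w,k}\cdot Y$ is the integral over $\Gamma_{w,k}$ of any compactly supported Thom form of $F$. Take one with very small support, and average its translates by the branches $s$. The result is again a Thom form. By Lemma \ref{lem:s}\,(2) and the last assertion of Lemma \ref{lem:ext}, its support meets $\Gamma_{w,k}$ only over the interior of $Y_R$, if $R$ is large.

Over the compact set $Y_R$, the Thom form with small support and the Mathai--Quillen form differ by the differential of a rapidly decreasing form. After scaling by $\lambda$, the resulting boundary term tends to $0$, since $\gamma^+-s$ has no zeros on $\partial Y_R$. So the limit in \eqref{eq:stokes} is $\Gamma_{w,k}\cdot Y$. Letting $R\to\infty$ finishes the proof.
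\end{proof}

The proposition shows that $Z_{\g,w}$ converges. The assertions on the exponents follow from Lemma \ref{lem:lattice}\,(4) and the observation after Definition \ref{def:N}.

If $X$ varies over a polydisc, then (H1) and (H2) apply to the total space of the family of the $Y$. So Lemmas \ref{lem:flat} and \ref{lem:key} hold locally uniformly in $X$, with differentials taken along $Y$. Hence $N_{w,k}$ is continuous in $X$. Being rational, it is constant. This proves (1).

The weight of a component in Definition \ref{def:N} is $\nu^{b/2-r_s}$ for $\g$. Long and short roots are exchanged in $\check\g$, so its weight for $\check\g$ is $\nu^{r_s-b/2}$. We have
\[
\nu^{b/2-r_s}\cdot\nu^{-10r_s-b}=\nu^{-12r_s}\cdot\nu^{r_s-b/2}.
\]
Multiplying \eqref{eq:poisson} by $\nu^{b/2-r_s}/(2r)!$ and integrating, we obtain \eqref{eq:S}.\qed

\section{The constant term}
We prove Theorem \ref{thm:main}\,(3). Suppose that a component of $\Gamma_{0,0}$ belonging to some $\gamma\neq0$ meets the zero section. Then the components belonging to $2\gamma,3\gamma,\dots$ pass through the same point. They are distinct, because divisibility is invariant under monodromy. This contradicts (H3). Hence $N_{0,0}$ is the weighted integral of $c_{2r}(F)/(2r)!$.

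Forgetting the $24$ marked points does not change $F$. So we may integrate over the stack of twisted stable maps of degree $1$ to $B\times BW$, on which $\C^*$ acts with tangent weight $\epsilon$ at $0\in B$. By \eqref{eq:genus0} and the Euler sequence,
\[
F\cong E_0\oplus E_\infty,\qquad E_x=H^1\bigl(C,V\otimes p^*\mathcal O(-x)\bigr).
\]
We localize with the natural linearizations of $E_0$ and $E_\infty$, as in the proof of the multiple cover formula in [FP].

At a fixed point, the cover of the main component is branched only at $0$ and $\infty$, with some monodromy $g$. Let $V_0,V_\infty\subset V^g$ be the invariants on the trees over $0$ and $\infty$; if there is no tree, we take $V^g$. By \eqref{eq:genus0}, $V^g\cong V^g/V_0\oplus V^g/V_\infty$. The normalization sequence shows that $E_0$ contains the flat bundle $V^g/V_\infty$ with weight $0$, and that $E_\infty$ contains $V^g/V_0$ with weight $0$. So the Euler class vanishes unless $V^g=0$.

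If $V^g=0$, then each side carries at least $r$ branch points, hence exactly $r$. Moreover $E_0$ and $E_\infty$ are then the cohomology groups of the main component. They have \v Cech bases $z^{\theta_i}$ and $z^{\theta_i-1}$. The multiset of the $\theta_i$ is stable under $\theta\mapsto1-\theta$, so the equivariant Euler class is the constant $(-\epsilon^2)^r(\theta_1\cdots\theta_r)^2$.

Now push forward to $B^{2r}$ by the branch points. There are $\binom{2r}r$ relevant fixed points, and each has tangent Euler class $(-\epsilon^2)^r$. Near such a point, the covers correspond to pairs of factorizations of $g$ and $g^{-1}$ into $r$ reflections, each pair counted with weight $1/|W|$. Reversal matches the factorizations of $g^{-1}$ with those of $g$. The weight $\nu^{b/2-r_s}$ is the product of the weights of the two factorizations. Summing, we obtain $N_{0,0}=|W|^{-1}\sum_gc_g^2$. The term of a Coxeter element is positive.\qed

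\smallskip
For $\mathfrak{sl}_n$, each $n$-cycle has $c_g=1/n$, so $N_{0,0}=1/n^3$. For $G_2$, the rotations of order $6$, $3$ and $2$ have $c_g^2=25/144$, $16/27$ and $9/16$, so $N_{0,0}=905/5184$.

\section{Relation to moduli spaces of sheaves}
We prove Theorem \ref{thm:A}. Here $W=S_n$ and $r=n-1$.

\subsection{Reduction to Gromov--Witten invariants}
For $\beta\in H^2(X,\Z)$ with $(\beta,f)=n$, put
\[
R_\beta=\sum_{a\mid\beta}\frac1{a^3}\,\chi\bigl(X^{[\beta^2/2a^2+1]}\bigr).
\]
By [KMPS], this is the reduced genus $0$ Gromov--Witten invariant of a K3 surface on which $\beta$ is a positive algebraic class. The Mukai vector $v=(n,\xi+df,m)$ and the class $\beta=no+\xi+(n-m)f$ have the same square. An integer $a$ divides $v$ if and only if it divides both $\beta$ and $d$. Hence Theorem \ref{thm:A} is equivalent to
\begin{equation}\label{eq:GW}
\sum_{\beta\in no+\xi+\Z f}R_\beta\,q^{\beta^2/2n}=\eta(\tau)^{-24n}\,Z_{\g,w}(\tau).
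\end{equation}

\subsection{Proof of \eqref{eq:GW}}
Let $M=\overline M_{0,0}(B,n)$. It is smooth of dimension $2r$, and $Y\to M$ has degree $(2r)!$. Let $\mathcal E$ be the bundle on $M$ with fibre $H^1(C,\varpi^*\cH^{-1})$ at $\varpi:C\to B$. The trace splits it into the constant line $H^1(B,\cH^{-1})$ and a bundle whose pull-back to $Y$ is $F$.

The line bundle $\cH^{-1}$ acts on $X$ by fibrewise translations, through the exponential map. So $s\in\mathcal E$ defines a twist $X_s\to C$ of $X\times_BC$. Let $\mathcal S_\beta$ be the analytic stack of such twists, together with a genus $0$ stable map to $X_s$ of degree $1$ over $C$ and of class $\beta$. The class is defined by a smooth trivialization of the $\cH^{-1}$-torsor.

Equivalently, $\mathcal S_\beta$ parametrizes stable maps $u$ to the smooth stack $[X/\cH^{-1}]$. It has the perfect obstruction theory $R\Gamma(u^*[\cH^{-1}\to T_X])$ relative to the stack of curves, of virtual dimension $2n-2=2r$. In a smooth trivialization, $u$ is a map to $X$ which solves a Cauchy--Riemann equation with an inhomogeneous term, bounded when $s$ is. By Gromov compactness, $\mathcal S_\beta\to\mathcal E$ is proper. Let $\Gamma_\beta$ be the push-forward of the virtual class.

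Over the constant line in $\mathcal E$ we find the stable maps to the family of Tate--Shafarevich twists $X_t$ of $X$, whose periods are $\sigma+tf$. The class $\beta$ becomes algebraic for exactly one $t$, and does so transversally. By base change of virtual classes, and the description of reduced invariants by such families ([BL], [MP]), the intersection number of $\Gamma_\beta$ with this line subbundle is $R_\beta$. We determine $\Gamma_\beta$ in two steps.

\smallskip\noindent
\emph{Step 1: the open part.} Let $M^\circ$ be the locus where $C$ is smooth and $\varpi$ is simply branched away from $\Delta$. Over $M^\circ$, the exponential sequence identifies the pairs consisting of $s$ and a section of $X_s$ with the classes $\tilde\gamma\in H^1(C,j_*\varpi^*\cR)$. Up to a universal sign, $s=\tilde\gamma^{0,2}$. The section has class
\[
no+\varpi_*\tilde\gamma-(\tilde\gamma^2/2)f .
\]
The classes with $\varpi_*\tilde\gamma=\xi$ project bijectively to the classes $\gamma\in L_w$, and $\tilde\gamma^2=\gamma^2+\xi^2/n$. So the class $\beta$ of the section satisfies $\beta^2/2n=k-n$, where $k=-\gamma^2/2$.

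A stable map consists of a section and of covers of the $24n$ nodal fibres of $X_s$. By the local computation of Bryan and Leung [BL], each nodal fibre contributes a factor $\prod_{m\geq1}(1-q^m)^{-1}$. Therefore, after projection to the trace-free part of $\mathcal E$,
\begin{equation}\label{eq:cycles}
\sum_\beta\Gamma_\beta\,q^{\beta^2/2n}
=\frac{\eta(\tau)^{-24n}}{(2r)!}\sum_k\Gamma_{w,k}\,q^k
\end{equation}
over $M^\circ$, where the cycles on the right are pushed forward from $Y$.

\smallskip\noindent
\emph{Step 2: the boundary.} Let $\varpi\in M$ have $\delta$ nodes lying over $\Delta$, and let $C'$ be the normalization of $C$ at these nodes. The restriction of $H^1(C,\varpi^*\cH^{-1})$ to $C'$ has a kernel of dimension at most $\delta$. Suppose that $X_s$ has a section. The component groups of the N\'eron model are finite, so a multiple of the torsor $\exp(s)$ is trivial on $C'$. Thus the restriction of $s$ to $C'$ lies in a countable set. Hence the image of $\mathcal S_\beta$ has fibres of dimension at most $\delta$ over $M$.

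For $\delta>0$, the maps with $\delta$ nodes over $\Delta$ have codimension at least $\delta+1$ in $M$, since $\operatorname{Aut}(B)$ moves the nodes away from $\Delta$. So the part of the image lying over $M\setminus M^\circ$ has dimension less than $2r$. It follows that $\Gamma_\beta$ is the closure of its restriction to $M^\circ$. The same is true of $\Gamma_{w,k}$ by definition.

\smallskip
Thus \eqref{eq:cycles} holds over all of $M$. Intersecting with the zero section gives \eqref{eq:GW}.\qed

\end{document}
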